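\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\bd}{\mathbf d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[Immersed stable minimal hypersurfaces]{Regularity and compactness of immersed stable minimal hypersurfaces with no size condition on the singular set}
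\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns stationary integral $n$-varifolds in an open set $U\subset\R^{n+1}$, $n\ge2$, whose smoothly immersed part is stable. The sheets may cross and branch, and the multiplicity is arbitrary. Points where smooth sheets intersect count as regular.

Call a point a \emph{junction point} if some tangent cone there is a sum of half-hyperplanes with a common boundary, but is not a sum of hyperplanes. Let $\cI(U)$ be the class of stationary integral $n$-varifolds in $U$ whose regular part is stable and whose junction points form an $\cH^{n-1}$-null set. (Section 2 has the precise definitions.) The last condition holds in particular when $\cH^{n-1}(\sing V)=0$. The main regularity result is as follows.

\begin{theorem}\label{main}
For each $\Lambda\ge1$ there are $\e,\alpha\in(0,1)$ and $C$, depending only on $n$ and $\Lambda$, with this property. Let $V\in\cI(B^{n+1}_2)$ satisfy $0\in\spt\|V\|$, $\|V\|(B_2^{n+1})\le\Lambda\omega_n2^n$ and
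\[
\hat E^2=\int_{B^n_1\times(-1,1)}|x^{n+1}|^2\,d\|V\|\le\e .
\]
Then in $B^n_{1/2}\times(-1,1)$ the varifold $V$ is the graph of a $q$-valued $C^{1,\alpha}$ function $u$, with $q\le\Lambda$ and $\|u\|_{C^{1,\alpha}(B^n_{1/2})}\le C\hat E$.
\end{theorem}

Wickramasekera \cite[Theorem 1.1]{W1} proved this for $\Lambda<3$ and $\cH^{n-2}(\sing V)<\infty$. The hypothesis on junction points cannot be relaxed to finiteness of their $\cH^{n-1}$-measure. Indeed, let $\sin\vartheta_1=\sin\vartheta_2=s$ and $\sin\vartheta_3=-2s$. The graph of the $3$-valued function $\{|x^1|\tan\vartheta_i\}$ is stationary and stable, and is as flat as we please for small $s$, but it is not $C^1$.

Theorem \ref{main} is deduced from a statement about the whole singular set.

\begin{theorem}\label{structure}
If $V\in\cI(U)$, then $\sing V$ is a countable union of compact $(n-2)$-rectifiable sets of finite $\cH^{n-2}$-measure. In particular it has zero $2$-capacity.
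\end{theorem}

The dimension $n-2$ is attained by the branched examples of \cite{SW1}. The class $\cI(U)$ is also compact.

\begin{theorem}\label{compactness}
Every sequence in $\cI(U)$ with locally bounded mass has a subsequence converging as varifolds to an element of $\cI(U)$.
\end{theorem}

\begin{corollary}\label{graphs}
Let $u$ be a $q$-valued real $C^1$ function with stationary graph. Then the singular set of the graph is countably $(n-2)$-rectifiable and has zero $2$-capacity.
\end{corollary}

These results are proved in Sections 7 and 8.

For embedded hypersurfaces, the theory of Schoen and Simon \cite{SS} needs a singular set of finite $\cH^{n-2}$-measure. Wickramasekera \cite{W2} replaced that hypothesis by the absence of classical singularities. Minter and Wickramasekera \cite{MW} treated varifolds near a plane of multiplicity $Q$ that have no classical singularities of density less than $Q$. This covers multiplicity $2$, but for $Q\ge3$ it forbids even two smooth sheets to cross.

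For immersions of arbitrary multiplicity, the earlier results assume at least that the singular set has zero $2$-capacity, and hence dimension at most $n-2$. Under that assumption Bellettini \cite{B} obtained a Lipschitz multi-valued graph near a plane, and Wang and Zhang \cite{WZ} did so near classical cones. Stanbury \cite{St} and Luchese \cite{L2} then improved Lipschitz to $C^{1,\alpha}$; theirs are the results closest to Theorem \ref{main}. The case $\cH^{n-2}(\sing V)=0$ was settled by Minter and Xiao \cite{MX}. Using \cite{KMW,L1}, the papers \cite{St,L2} also bound by $n-2$ the dimension of the singular set of a limit. They leave open, for $n\ge3$, whether its capacity vanishes. Corollary \ref{graphs} proves the conjecture to which \cite{L2} reduces that question. Rectifiability of the branch set was known for two-valued minimal graphs \cite{KW} and for multi-valued harmonic functions \cite{St}.

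Two questions are not settled here. We obtain $\sigma$-finiteness of $\cH^{n-2}$ on the singular set, not the local finiteness conjectured in \cite{B}. We also do not find the best exponent $\alpha$.

The proof has two main parts. The first (Section 4) shows that the branch set of a $W^{2,2}$ multi-valued minimal graph is rectifiable. It uses a frequency function centered at the average of the sheets, with a stopping time argument in place of a center manifold. The second (Sections 5 and 6) removes the assumption on the size of the singular set. It rests on an inequality of \L ojasiewicz type, valid for every stationary integral varifold of codimension one: the distance of the mass ratio from $\frac12\mathbf Z$ is quadratically small in the failure of the varifold to be a cone with an $(n-1)$-dimensional axis. This gives decay of the mass ratio at most of the points that matter. A blow-up argument then gives decay at all of them.

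Several ideas are borrowed. Lemma \ref{schauder} uses the null Lagrangian comparison of \cite{St}. Proposition \ref{tilt} is essentially due to \cite{B,MX,WZ}, and we include a short proof. Section 4 draws on the frequency functions of \cite{Alm,GL,K}, the stopping time constructions of \cite{DS3}, the truncation of \cite{SW2}, and the use of Reifenberg theorems in \cite{NV1,DMSV}. Section 5 uses Allard's constancy lemma \cite{Al}, vector fields like those of \cite{S2}, and the counting method of \cite{CN}. The use of a \L ojasiewicz inequality to obtain decay at most points goes back to \cite{S3}. Section 6 uses the monotonicity formula in the manner of \cite{HS,W1}.

\section{Notation and preliminaries}

$B_r(X)$ is an open ball of $\R^{n+1}$ or $\R^n$, according to context, and $B_r=B_r(0)$. We write $\pi_L$ for orthogonal projection onto $L$, and $V_{X,r}$ for the image of $V$ under $Y\mapsto(Y-X)/r$. The density of $V$ is $\Theta$, and $\nu$ is its unit normal, defined almost everywhere up to sign. Integrals over subsets of $\R^{n+1}$ are taken with respect to $\|V\|$. Constants may depend on $n$ and on the mass bounds in force. For varifolds we refer to \cite{S1}.

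A point of $\spt\|V\|$ is \emph{regular} if near it $V$ is a finite sum of smooth embedded minimal hypersurfaces, which may intersect or coincide. The other points of the support form $\sing V$. The sheets through the regular points form an immersed manifold $M$, in which we repeat each component according to its multiplicity. The regular part is \emph{stable} if
\begin{equation}\label{stab}
\int_M|A|^2\zeta^2\le\int_M|\nabla\zeta|^2\qquad\text{for all }\zeta\in C^1_c(M),
\end{equation}
where $A$ is the second fundamental form. This is automatic if $\nu\cdot p\ne0$ on $M$ for a fixed vector $p$, because $|\nu\cdot p|$ is then a positive Jacobi field.

A \emph{book} is a stationary integral cone invariant under translations along an $(n-1)$-dimensional subspace. It is a sum of half-hyperplanes, so its density lies in $\frac12\mathbf Z$. It is \emph{paired} if it is a sum of hyperplanes; a single hyperplane with multiplicity is allowed. For a sum of hyperplanes $\bP$, the set of their unit normals, with both signs, is $\cN(\bP)$.

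A set is \emph{thin} if it is covered by countably many compact $(n-2)$-rectifiable sets of finite $\cH^{n-2}$-measure. A stationary integral varifold is \emph{tame} if its regular part is stable and its singular set is thin. Thus Theorem \ref{structure} says that every $V\in\cI(U)$ is tame. We use three known facts about stationary integral varifolds.

\begin{itemize}
\item[(P1)] For a compact thin set there are Lipschitz functions $0\le\zeta\le1$, equal to $1$ near the set, with $\int(\zeta^2+|\nabla\zeta|^2)$ arbitrarily small. For sets of finite measure this is the Federer--Ziemer construction in \cite[Section 3]{W1}. In general, take summable errors and then the maximum of finitely many such functions.
\item[(P2)] The set $S(V)$ of points of the support at which no tangent cone is a book is thin. Indeed, by \cite{NV2} it is a countable union of quantitative strata, each rectifiable and of locally finite $(n-2)$-dimensional Minkowski content.
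\item[(P3)] If $h$ is the signed distance to an affine hyperplane, the mean value and Caccioppoli inequalities give
\[
\sup_{\spt\|V\|\cap B_{1/2}}h^2+\int_{B_{1/2}}|\nabla h|^2\le C\Big(\int_{B_1}|h|\Big)^2 .
\]
\end{itemize}

Fix a non-increasing function $\psi\ge0$ with $\psi(|X|)\in C_c^\infty(B_1)$, $-\psi'(s)\ge cs$ on $[0,\frac12]$ for some $c>0$, and $\int_{\R^n}\psi(|x|)\,dx=1$. The mass ratio $\Phi(z,r)=r^{-n}\int\psi(|X-z|/r)$ tends to $\Theta(z)$ as $r\to0$, and
\[
r\partial_r\Phi(z,r)=r^{-n}\int\frac{-\psi'(|X-z|/r)}{r|X-z|}\,((X-z)\cdot\nu)^2 .
\]
Hence
\begin{equation}\label{mono}
r^{-n-2}\int_{B_r(z)}((X-z)\cdot\nu)^2\le C\big(\Phi(z,4r)-\Phi(z,2r)\big).
\end{equation}
Put
\[
\bd(V,V')=\sup\Big\{\int f\,d\|V\|-\int f\,d\|V'\| : f\in C^1_c(B_1),\ |Df|\le1\Big\}.
\]
For stationary integral varifolds, convergence in $\bd$ implies varifold convergence in $B_1$. If $B_r(X)\subset B_1$, then $\bd(V_{X,r},V'_{X,r})\le r^{-n-1}\bd(V,V')$. By stationarity, the derivative of $\int f\,d\|V\|$ under dilation of $V$ is $-\int(X\cdot\nu)(Df\cdot\nu)$, and under translation it is $-\int(e\cdot\nu)(Df\cdot\nu)$. So the Cauchy--Schwarz inequality gives, for $s<r$ and $|e|\le1$,
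\begin{align}
\bd(V_{z,s},V_{z,r})^2&\le C\big(\Phi(z,2r)-\Phi(z,2s)\big)\log(r/s),\label{dil}\\
\bd(V,V_{e,1})^2&\le C\int_{B_2}(e\cdot\nu)^2 .\label{tra}
\end{align}

For $q$-valued functions we follow \cite{DS1}. A real $q$-valued function $u=\{u_1,\dots,u_q\}$ has average $\bar u$ and jet $Ju=\{(u_i,Du_i)\}$. Quadratic expressions such as $|Du|^2$ and $u\,Du$ are summed over $i$. We say that $u\in C^{1,\alpha}$ if $Ju\in C^{0,\alpha}$, and we use the corresponding norm. Let $\cF$ be the class of locally Lipschitz $u$ such that $Ju\in W^{1,2}_{\rm loc}$ and each $D^2u_i$ is symmetric almost everywhere. Call $u\in\cF$ \emph{minimal} if each value solves the minimal surface equation almost everywhere. In that case $|\Delta u|\le\sup|Du|^2\,|D^2u|$.

If $u\in\cF$ and $Ju$ is continuous, then near any point $x$ the function $u$ splits into pieces in $\cF$, one for each distinct value of $Ju(x)$. In particular $u$ is differentiable at $x$.

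\section{Blow-ups of tame varifolds}

For a $q$-valued $W^{1,2}$ map $v$ into $\R^n$ and a Lipschitz function $\zeta$ of compact support,
\begin{equation}\label{null}
\int\zeta\sum_i\big(D_kv_i^lD_lv_i^k-(\dv v_i)^2\big)=-\int\sum_i\big(v_i^kD_kv_i^l-v_i^l\dv v_i\big)D_l\zeta .
\end{equation}
For Lipschitz $v$ this is Stokes' theorem on the graph of $v$ \cite[Theorem 2.1]{DS2}. The general case follows by Lipschitz approximation \cite[Proposition 4.4]{DS1}. If $v$ is bounded, $\zeta$ may be any bounded $W^{1,2}$ function of compact support. In particular, if $u$ is minimal with small gradient and $p\in\R^n$, then
\begin{equation}\label{cacc}
\int\zeta^2|D^2u|^2\le C\int|Du-p|^2|D\zeta|^2 .
\end{equation}

\begin{lemma}\label{schauder}
There are $\tau,\alpha\in(0,1)$, depending on $n$ and $q$, with this property. Let $w\in\cF$ satisfy $|\Delta w|\le\tau|D^2w|+f$ in $B_1$, where $\int_{B_r(x)}f^2\le F^2r^{n-2+2\alpha}$ for all balls in $B_1$. Put $\Gamma=F+\|Dw\|_{L^2(B_1)}$. Then
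\[
\int_{B_r(x)}|D^2w|^2\le C\Gamma^2r^{n-2+2\alpha}\qquad(x\in B_{3/4},\ r\le\tfrac18).
\]
Moreover $\|Dw\|_{C^{0,\alpha}(B_{1/2})}+[Jw]_{\alpha,B_{1/2}}\le C\Gamma$.
\end{lemma}

\begin{proof}
Apply \eqref{null} to $v=Dw$. The sum on the left is $|D^2w|^2-|\Delta w|^2$, so $\int_{B_{7/8}}|D^2w|^2\le C\Gamma^2$. Now let $v'$ be Dirichlet minimizing in $B_r(x)$ and equal to $v$ outside. By \eqref{null}, the sum on the left has the same integral over $B_r(x)$ for $v'$ as for $v$, and for $v'$ it is at most $|Dv'|^2$. By \cite[Proposition 3.10]{DS1} there is $\alpha>0$ such that, for almost every $r$,
\[
\int_{B_r(x)}|Dv'|^2\le\frac r{n-2+4\alpha}\int_{\partial B_r(x)}|Dv|^2 .
\]
Thus $y(r)=\int_{B_r(x)}|D^2w|^2$ satisfies
\[
(1-2\tau^2)\,y\le\frac{ry'}{n-2+4\alpha}+2F^2r^{n-2+2\alpha}.
\]
For small $\tau$, integration gives the first assertion. The second is Morrey's estimate \cite[Proposition 2.14]{DS1}.
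\end{proof}

Call $w$ \emph{harmonic} if $Jw$ is locally a uniform limit of continuous jets $Jw^{(j)}$, where $w^{(j)}\in\cF$ and $\Delta w^{(j)}\to0$ in $L^2$. Then $\bar w$ is harmonic. The chain rule and \eqref{null} give in the limit
\begin{equation}\label{harm}
\begin{gathered}
\dv(w\,Dw)=|Dw|^2,\qquad \dv\big(|Dw|^2I-2Dw\otimes Dw\big)=0,\\
\Delta|Dw|^2\ge2|D^2w|^2 .
\end{gathered}
\end{equation}
The first two identities make Almgren's frequency monotone \cite[Section 3.4]{DS1}. So on a connected domain, $w$ cannot vanish on an open set unless $w\equiv0$. The same holds for $Dw$. To see this, take a ball on which $Dw=0$ and a point $x$ of its boundary. Split $w$ near $x$ according to the values of $w(x)$, subtract those values, and apply the previous statement to each piece.

\begin{proposition}\label{tilt}
Let $\bC$ be a paired book and let $\sigma,\Lambda>0$. There is $\e>0$ such that, if $V$ is tame in $B_1$ with mass at most $\Lambda$ and $\int_{B_1}\dist^2(\nu,\cN(\bC))\le\e$, then $\dist(\nu,\cN(\bC))\le\sigma$ on $M\cap B_{1/2}$.
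\end{proposition}

\begin{proof}
Let $L$ be an axis of $\bC$. Write $\nu=(\xi,\eta)\in\R^2\times L$ and $t=|\eta|$. Choose a smooth even function $f\ge0$ on $S^1$ with zero set $\cN(\bC)$. On the hemisphere $\{(\xi,t)\in S^2:t\ge0\}$, the Dirichlet kernel of $\Delta+2$ is spanned by $t$. Hence $(\Delta+2)F=c_0$ has a smooth solution with boundary values $f$, even in $\xi$, where $c_0=\pi^{-1}\int f>0$. Extend $F$ homogeneously with degree one, and put
\[
G=F(\xi,t)+Kt .
\]
For large $K$, the function $G$ is nonnegative on $S^n$ and vanishes exactly on $\cN(\bC)$.

Regard $G$ as a function on $M$. Where $t>0$ we have $\Delta G+|A|^2G=D^2G:A^2$. Let $E=L\cap\eta^\perp\subset T_XM$, and let $b$ be the norm of $A|_E$. The Hessian $D^2G$ is $D^2F$ on $\R^2\oplus\R\eta$ and $t^{-1}(F_t+K)I$ on $E$. Up to an error $O(b)$, $A$ is a trace-free symmetric map $A_0$ of the $2$-plane $T_XM\cap E^\perp$, and $A_0^2=\frac12|A_0|^2I$ on that plane. So for large $K$,
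\begin{equation}\label{sub}
\Delta G+|A|^2G\ge\tfrac12c_0|A|^2-Cb|A|+(K-C)b^2\ge\tfrac14c_0|A|^2 .
\end{equation}
On a component where $t\equiv0$ we have $A=0$. On any other component $\{t=0\}$ is a null set, and the singular part of $\Delta t$ is nonnegative because $\Delta t\ge-|A|^2t$. Since $F_t+K>0$, \eqref{sub} holds weakly on all of $M$.

Let $0<k\le c_0/8$. Use $(G-k)_+\zeta$ in \eqref{stab} and apply \eqref{sub}. This gives
\[
\int|A|^2(G-k)_+\zeta^2\le C\int(G-k)_+^2|\nabla\zeta|^2 .
\]
By (P1) it holds for all $\zeta\in C_c^1(B_1)$. Since $|\nabla G|\le C|A|$, for $k<l\le1$ we get
\[
\int|\nabla((G-l)_+\zeta)|^2\le\frac C{l-k}\int(G-k)_+^2|\nabla\zeta|^2 .
\]
Let $Y_i$ be the integral of $(G-(2-2^{-i})k)_+^2$ over $B_{1/2+2^{-i-1}}$, with $k$ small. The Michael--Simon inequality gives $Y_{i+1}\le C(k)^{i+1}Y_i^{1+2/n}$. If $\e$ is small then $Y_i\to0$, so $G\le2k$ in $B_{1/2}$.
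\end{proof}

\begin{lemma}\label{sheets}
Let $V$ be tame in $B^n_1\times(-1,1)$. Let $M'$ be a union of components of $M$ on which $|x^{n+1}|\le\frac12$ and $\nu$ is sufficiently close to $\pm e_{n+1}$. Then, up to a null set, $M'$ is empty or is the graph of a minimal $u\in\cF$, and
\[
\|u\|_{C^{1,\alpha}(B_{1/2})}+\|D^2u\|_{L^2(B_{1/2})}\le C\|Ju\|_{L^2(B_1)} .
\]
\end{lemma}

\begin{proof}
The projection $S$ of $\sing V\cap\{|x^{n+1}|\le\frac12\}$ is relatively closed and thin. So $B_1^n\setminus S$ is connected, and over it $M'$ is a covering with a fixed number of sheets. Almost every line misses $S$, so the ordered heights extend to Lipschitz functions on $B_1^n$. Differentiating the minimal surface equation gives \eqref{cacc} for $\zeta$ vanishing near $S$, and then for all $\zeta$ by (P1). Hence $u\in\cF$, and Lemma \ref{schauder} applies.
\end{proof}

We can now describe the blow-up. For $X\in M$ and an affine hyperplane $P$ with unit normal $p$, put
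\[
g_r(X,P)=r^{-1}\dist(X,P)+\dist(\nu(X),\{\pm p\}).
\]
Let $t_j\to0$, and let $P_{j,1},\dots,P_{j,Q}$ be convergent sequences of affine hyperplanes. Let $\Omega$ be open. Suppose that near each compact subset of $\Omega$, for large $j$, the varifold $V_j$ is tame with bounded mass and $\min_ig_1(\cdot,P_{j,i})=O(t_j)$ on $M_j$.

Along a subsequence, the planes fall into classes $a=1,\dots,k$, of sizes $q_a$. Two planes are at distance $O(t_j)$ if they are in the same class, and their distance divided by $t_j$ tends to infinity otherwise. Choose a reference plane $P^a_j\to P^a$ within $O(t_j)$ of class $a$. Let $(x,h)$ be coordinates along and normal to $P_j^a$, and identify $P^a_j$ with $P^a$ by rigid motions tending to the identity.

Locally, each component of $M_j$ stays near a single class. By Lemma \ref{sheets}, the components near class $a$ form the graph of a function $u^a_j$. Along a subsequence, $u_j^a/t_j$ converges locally in $C^1$ to a harmonic function $w^a$ on $P^a\cap\Omega$. We call $(w^a)$ the \emph{blow-up}.

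For $\varphi\in C^1_c((P^a\cap\Omega)\times\R)$, the functions $f_j=\varphi(x,h/t_j)$ satisfy
\begin{equation}\label{test}
\int f_j\,d\|V_j\|\to\int\sum_i\varphi(x,w^a_i(x))\,dx,\qquad t_j\Lip f_j\to\sup|\partial_h\varphi| .
\end{equation}
The other classes do not contribute, because they meet $\spt f_j$ only in slabs whose width tends to zero. Suppose also that $V_j$ is locally within $O(t_j)$ of $\sum_i|P_{j,i}|$ in the distance $\bd$. Then $w^a$ has exactly $q_a$ values: apply \eqref{test} to both sequences, with $\varphi=\chi(x)\gamma(h/T)$, $\gamma(0)=1$, and let $T\to\infty$.

\begin{lemma}\label{linear}
Let $\bC$ be a paired book and $Q\ge1$. Let $V$ be stationary with bounded mass in $B_2$ and tame in $B_1$. Let $P_1,\dots,P_Q$ be affine hyperplanes whose normals are sufficiently close to $\cN(\bC)$. Then on $M\cap B_{1/2}$,
\[
\min\{1,\min_ig_1(\cdot,P_i)\}\le C\int_{B_1}\dist(X,\textstyle\bigcup_iP_i),
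\]
where $C$ depends only on $\bC$, $Q$ and the mass bound.
\end{lemma}

\begin{proof}
Let $m(Y,r)$ be the supremum of $\min\{1,\min_ig_r(\cdot,P_i)\}$ over $M\cap B_r(Y)$. We claim that, for $B_r(Y)\subset B_1$,
\[
m(Y,r/2)\le2^{-n-2}m(Y,r)+Cr^{-n-1}\int_{B_r(Y)}\dist(X,\textstyle\bigcup_iP_i).
\]
The lemma follows by absorption: the number $\Gamma=\sup\{r^{n+1}m(Y,r):B_{2r}(Y)\subset B_1\}$ then satisfies $\Gamma\le\frac12\Gamma+C\int_{B_1}\dist(X,\bigcup_iP_i)$.

Suppose the claim fails for a sequence $V_j$, rescaled so that $B_r(Y)=B_1$, with $C=j$ and with normals tending to $\cN(\bC)$. Discard planes that go to infinity. The limit of $V_j$ is supported in the limit planes. By Proposition \ref{tilt} and Lemma \ref{sheets}, $t_j=\sup_{M_j\cap B_{3/4}}\min_ig_1(\cdot,P_{j,i})$ tends to zero. Also $t_j$ is comparable to $m_j(0,\frac12)$, and the integral is $o(t_j)$.

Blow up by $t_j$. The graph of $w^a$ lies in the union of the graphs of the affine functions obtained from the planes of class $a$. So each value of $Jw^a$ is the jet of one of these functions, first almost everywhere and then everywhere by continuity. Thus $m_j(0,\frac12)=o(t_j)$, a contradiction.
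\end{proof}

\begin{lemma}\label{paired}
A book which is a limit of tame varifolds in $B_1$ is paired.
\end{lemma}

\begin{proof}
By \eqref{stab} and (P1), $\int|A|^2$ is locally bounded along the sequence. So for a smooth even function $\chi$ and $Y\in C^1_c(B_{1/2})$,
\[
\Big|\int\chi(\nu)\dv_MY\Big|\le C\int|A||Y|\le C\|Y\|_{L^2}.
\]
The bound by $C\|Y\|_{L^2}$ passes to the limit. Choose $\chi$ to select the normals of one hyperplane. The first variation of the selected part then has no mass on the axis, so opposite half-hyperplanes have equal multiplicity.
\end{proof}

\section{The branch set of a minimal graph}

\begin{theorem}\label{branch}
There is $\tau_1=\tau_1(n,q)>0$ with this property. If $u\in\cF$ is minimal and $|Du|\le\tau_1$, then outside a thin set $u$ is locally a sum of smooth solutions of the minimal surface equation.
\end{theorem}

We may suppose that $u$ is defined on $B_8$. Put $w=\{u_i-\bar u\}$, $K=\{Jw=0\}$ and $\kappa=|D^2u|$. By Lemma \ref{schauder}, $u\in C^{1,\alpha}$ and $\int_{B_r(x)}\kappa^2\le Cr^{n-2+2\alpha}$ for balls in $B_1$. Let $a=I-D\bar u\otimes D\bar u/(1+|D\bar u|^2)$. Subtracting from the equation for $u_i$ the average of all $q$ equations, we get
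\begin{equation}\label{weq}
|a:D^2w_i|\le C\tau_1\kappa|Dw|,\qquad|Da|\le C\kappa .
\end{equation}
Apply Lemma \ref{schauder} to $w$, with $F=C\tau_1\sup|Dw|$, and absorb this term as in Lemma \ref{linear}. For $B_s(x)\subset B_1$ and $B=B_{s/2}(x)$, the result is
\begin{equation}\label{wreg}
\sup_B|Dw|^2+s^{2\alpha}[Dw]_{\alpha,B}^2+s^{2-n}\int_B|D^2w|^2\le Cs^{-n}\int_{B_s(x)}|Dw|^2 .
\end{equation}

The coefficients $a$ need not be Lipschitz. The next lemma is a substitute.

\begin{lemma}\label{weight}
Let $z\in K\cap B_{1/2}$ and $r\le\frac18$. Let $\Omega$ be convex with $B_{r/2}(z)\subset\Omega\subset B_r(z)$. Then
\[
\int_\Omega\kappa|Dw|^2\le Cr^{\alpha-1}\int_\Omega|Dw|^2,\qquad\int_\Omega\kappa|w|^2\le Cr^{\alpha-1}\int_\Omega|w|^2 .
\]
\end{lemma}

\begin{proof}
Fix $x\in\Omega$, and put $s_i=4^{-i}r$ and $m_i=\sup_{B_{s_i}(x)}|Dw|$. Then $m_0\le Cr^\alpha$, since $z\in K$. We first show that if $m_i\le16^{-i}m_0$ for all $i\le j$, then
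\begin{equation}\label{kap}
s_j^{-n}\int_{B_{s_j/4}(x)}\kappa^2\le Cr^{2\alpha-2}.
\end{equation}
Let $b(p)=p/\sqrt{1+|p|^2}$ for $|p|\le1$. Extend $b$ as the gradient of a smooth uniformly convex function whose derivatives of order at least two are bounded. Then $\dv b(D\bar u)=\dv f$ with $|f|\le C|Dw|$. Let $h_i$ solve $\dv b(Dh_i)=0$ in $B_{s_i}(x)$, with boundary values $\bar u$. The energy estimate gives
\[
s_i^{-n}\int_{B_{s_i}(x)}|D\bar u-Dh_i|^2\le Cm_i^2 .
\]
Interior estimates give $|D^2h_0|\le Cr^{\alpha-1}$ on $B_{r/2}(x)$. Applied to the linear equation for $h_{i+1}-h_i$, they give
\[
|D^2(h_{i+1}-h_i)|\le Cm_i/s_i\le C4^{-i}r^{\alpha-1}\quad\text{on }B_{s_{i+1}/2}(x).
\]
Hence $|D^2h_j|\le Cr^{\alpha-1}$ on $B_{s_j/2}(x)$. Now \eqref{cacc} with $p=Dh_j(x)$ proves \eqref{kap}.

Suppose that $m_{i+1}\le m_i/16$ for every $i$. Then \eqref{kap} gives $\kappa(x)\le Cr^{\alpha-1}$ at almost every such $x$, so these points contribute an admissible amount.

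Otherwise let $j$ be the first index with $m_{j+1}>m_j/16$, and put $s=s_j$. We claim that, for small $\tau_1$, every ball $B'\subset B_{s/20}(x)$ of radius $s/80$ satisfies
\begin{equation}\label{uc}
\int_{B'}|Dw|^2\ge cs^nm_j^2,\qquad\int_{B'}|w|^2\ge cs^{n+2}m_j^2 .
\end{equation}
If not, take counterexamples with $\tau_1\to0$ and $c\to0$, normalized so that $s=m_j=1$. Group the values of $w$ that stay at bounded distance from each other, and subtract a constant from each group. By \eqref{weq} and \eqref{wreg}, the groups converge locally in $C^1$ to harmonic functions. Their gradients vanish on a ball, and hence everywhere. This contradicts $m_{j+1}>\frac1{16}$.

By \eqref{uc}, the suprema of $|Dw|^2$ and $|w|^2$ over $B_s(x)$ are at most a constant times their means over $B'$. By convexity we may take $B'\subset\Omega$. Then \eqref{kap} gives
\[
\int_{B_{s/4}(x)}\kappa|Dw|^2\le Cr^{\alpha-1}\int_{\Omega\cap B_{s/20}(x)}|Dw|^2,
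\]
and likewise for $|w|^2$. The Vitali covering lemma finishes the proof.
\end{proof}

Let $K'=\partial K\cap\overline B_{1/4}$. Until the end of the proof of Theorem \ref{branch}, constants may depend on $u$.

\begin{lemma}\label{freq}
There are $r_0>0$ and continuous functions $N$, $\delta$ on $K'\times(0,r_0]$ such that $\int_0^{r_0}\delta(z,r)^2\,dr/r\le C$ and
\begin{gather}
\int_{B_{4r}(z)}\big(|w|^2+r^2|Dw|^2\big)\le C\int_{B_r(z)}|w|^2,\label{doub}\\
\int_{B_{2r}(z)}|(x-z)\cdot Dw-N(z,r)w|^2\le C\delta(z,r)^2\int_{B_{2r}(z)}|w|^2 .\label{hom}
\end{gather}
\end{lemma}

\begin{proof}
After an affine change of variables, $z=0$ and $a(0)=I$. Put $\mu=ax\cdot x/|x|^2$, $Y=ax/\mu$, $e=aDw\cdot Dw$ and $\phi=(r^2-|x|^2)_+$. Then $Y\cdot x=|x|^2$ and $|DY-I|\le C(|x|^\alpha+|x|\kappa)$. Define
\begin{gather*}
H=\int\mu|w|^2\phi,\qquad I_0=\int\mu\,w\,(Y\cdot Dw)\,\phi,\\
I_1=\int\mu|Y\cdot Dw|^2\phi,\qquad\cD=\int e\,\phi^2 .
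\end{gather*}
Here $H(r)>0$, since $z$ is not an interior point of $K$. By the layer cake formula, Lemma \ref{weight} also holds with the weights $\phi$ and $\phi^2$. We use it below on each error term containing $\kappa$.

By \eqref{weq}, $\dv(aDw_i)=O(\kappa|Dw|)$. In $B_r$ we therefore have
\begin{align*}
\dv(|w|^2ax)&=n\mu|w|^2+2\mu\,w\,Y\cdot Dw+O\big((r^\alpha+r\kappa)|w|^2\big),\\
\dv\big(eY-2(Y\cdot Dw)aDw\big)&=(n-2)e+O\big((r^\alpha+r\kappa)|Dw|^2\big).
\end{align*}
Integrating these against $\phi$ and $\phi^2$ respectively gives
\[
rH'=(n+2+O(r^\alpha))H+2I_0,\qquad r\cD'=(n+2+O(r^\alpha))\cD+8I_1 .
\]
Also $4I_0=\cD+T$, where $T=\int w\dv(aDw)\,\phi^2$. Since $r\cD'=4r^2\int e\phi$, Lemma \ref{weight} and the Cauchy--Schwarz inequality give
\[
|T|\le Cr^\alpha(H\cD)^{1/2},\qquad|rT'|\le Cr^\alpha(Hr\cD')^{1/2}.
\]
For small $r$ it follows that $I_0\ge-H/2$ and $\cD\le C(H+|I_0|)\le C(H+\sqrt{HI_1})$. Therefore
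\[
rI_0'=(n+2)I_0+2I_1+O\big(r^\alpha(H+\sqrt{HI_1})\big).
\]
Put $N_0=I_0/H$ and $\delta_0^2=I_1/H-N_0^2=H^{-1}\int\mu|Y\cdot Dw-N_0w|^2\phi$. We obtain
\[
rN_0'\ge2\delta_0^2-Cr^\alpha(1+|N_0|+\delta_0)\ge\delta_0^2-Cr^\alpha(1+N_0).
\]
At a fixed small radius, $N_0$ is continuous in $z$, and so bounded on $K'$. Hence $N_0$ and $\int\delta_0^2\,dr/r$ are uniformly bounded. Then $H(2r)\le CH(r)$ and $\cD\le CH$, which give \eqref{doub}. Since $Y=x+O(|x|^{1+\alpha})$, \eqref{hom} holds with $N=N_0(8r)$ and $\delta=\delta_0(8r)+r^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{branch}]
We use induction on $q$. Off $K$ the function $u$ splits locally into pieces with fewer values. In the interior of $K$ it is a multiple of a smooth solution. So it suffices to show that $K'$ is thin.

For $y\in K'$, consider the quadratic form on $\R^n\times\R$ given by
\[
\mathcal Q_{y,r}(\xi,c)=\int_{B_r(y)}|r\,\xi\cdot Dw+c\,w|^2\Big/\int_{B_r(y)}|w|^2 .
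\]
We claim that for small $r$ it has three eigenvalues bounded below by a positive constant. Suppose not. By \eqref{doub}, \eqref{weq} and \eqref{wreg}, rescalings of $w$ converge to a function $v\not\equiv0$ with $Jv(0)=0$, which is harmonic after a linear change of variables. It satisfies $\xi\cdot Dv_i+cv_i=0$ for all $(\xi,c)$ in a subspace of dimension $n-1$. Since $v\not\equiv0$, this subspace projects injectively to $\R^n$. So in suitable orthogonal coordinates, $v_i(x',t)=\exp(\gamma\cdot x')v_i(0,t)$ near $0$, for some $\gamma\in\R^{n-1}$. The second identity of \eqref{harm} becomes
\[
\partial_t\big(|\partial_tv|^2+|\gamma|^2|v|^2\big)=0 .
\]
The bracket is continuous and vanishes at the origin. Thus $v=0$ near $0$, and so $v\equiv0$. This proves the claim.

Let $z\in K'\cap B_r(y)$. Subtract the expressions in \eqref{hom} for $y$ and $z$, and use \eqref{doub}. This gives
\[
\mathcal Q_{y,r}\big((z-y)/r,\ N(z,r)-N(y,r)\big)\le C\big(\delta(y,r)^2+\delta(z,r)^2\big).
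\]
By the claim there is an affine $(n-2)$-plane $L_{y,r}$, independent of $z$, with
\begin{equation}\label{beta}
\dist(z,L_{y,r})\le Cr\big(\delta(y,r)+\delta(z,r)\big).
\end{equation}

Put $d=n-2$, and for a measure $\mu$ let $D_\mu(y,t)=\inf_Lt^{-d-2}\int_{B_t(y)}\dist^2(\cdot,L)\,d\mu$, the infimum being over affine $d$-planes. Theorems 3.3 and 3.4 of \cite{NV1} provide $\delta_n>0$ and $C_n$ as follows. Suppose that
\begin{equation}\label{reif}
\int_{B_r(x)}\int_0^rD_\mu(y,t)\,\frac{dt}t\,d\mu(y)\le\delta_nr^d\qquad\text{for all }B_r(x)\subset B_2 .
\end{equation}
If $\mu=\sum_is^d\delta_{z_i}$ with the balls $B_s(z_i)$ disjoint, then $\mu(B_1)\le C_n$. If $\mu$ is the restriction of $\cH^d$ to a set, then the part of that set in $B_1$ is rectifiable.

Fix a small $\e>0$, and let $K_m=\{z\in K':\int_0^{1/m}\delta(z,r)^2\,dr/r\le\e\}$. These sets are compact and cover $K'$. If $n=2$, we may take $L_{y,r}=\{y\}$, and \eqref{beta} shows directly that $K_m$ is finite. In general, let $\mu$ be a measure on $K_m$ with $\mu(B_t(x))\le\Gamma t^d$ for $t\le2r\le1/m$. By \eqref{beta} and Fubini's theorem, the left side of \eqref{reif} is at most $C\Gamma^2\e r^d$.

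Take first the discrete measure above, with $z_i\in K_m$. Only radii $t\ge s$ matter, as $D_\mu(y,t)=0$ for $t<s$. Suppose that $\mu(B_t(x))\le C_nt^d$ for all $x$ and $s\le t\le r$. By covering, the same holds up to radius $8r$ with a larger dimensional constant. For small $\e$, \eqref{reif} then restores the constant $C_n$ up to radius $2r$. By induction the bound holds for all $t\le1/(8m)$, whatever $s$ is. Letting $s\to0$ gives $\cH^d(K_m\cap B_t(x))\le Ct^d$. Now \eqref{reif} applies to the restriction of $\cH^d$ to $K_m$, so $K_m$ is rectifiable.
\end{proof}

We shall also need a criterion for membership of $\cF$.

\begin{lemma}\label{sobolev}
Let $u$ be a $q$-valued function with stationary graph and Lipschitz constant $\tau$, and let $w=\{u_i-\bar u\}$. Suppose that $w=0$ on a closed set $K$, that $u$ is in $\cF$ and minimal off $K$, and that $|Dw|\le C_0\dist(\cdot,K)^\beta$ for some $\beta>0$. If $\tau\le\tau_2(n,q,\beta)$, then $u\in\cF$ and $u$ is minimal.
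\end{lemma}

\begin{proof}
The function $\lambda=|Dw|$ is continuous. Fix a cut-off function $\zeta$, and put $I(\e)=\int_{\{\lambda>\e\}}\zeta^2|D^2w|^2$. Below, $C'$ may depend on $\zeta$ and $C_0$, while $C$ may not. By \eqref{cacc}, $I(\e)\le C'\e^{-2/\beta}$ for $\e\le1$. With the test function $(\lambda-\e)_+\zeta$, \eqref{cacc} also gives
\[
\int_{\{\lambda>2\e\}}\zeta^2\lambda^2|D^2u|^2\le CI(\e)+C' .
\]
Next use \eqref{null} with $v=Dw$ and the test function $g(\lambda)\zeta^2$, where $g(\lambda)=(1-2\e/\lambda)_+$. The terms on the right containing $g'$ are at most
\[
\zeta^2\lambda g'\big(|\Delta w||D\lambda|-|D\lambda|^2\big)\le\zeta^2|\Delta w|^2\,1_{\{\lambda>2\e\}} .
\]
Together with \eqref{weq}, this yields
\[
I(4\e)\le C\int_{\{\lambda>2\e\}}\zeta^2|\Delta w|^2+C'\le C\tau^2I(\e)+C' .
\]
If $C\tau^2\le\frac12\,4^{-2/\beta}$, iteration and the first bound give $I(\e)\le2C'$ for all $\e$. As $Jw$ is continuous and vanishes on $K$, it lies in $W^{1,2}_{\rm loc}$.

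Stationarity gives $\dv\sum_ib(D\bar u+Dw_i)=0$. So $\bar u\in W^{2,2}_{\rm loc}$ by difference quotients. Almost everywhere on $K$ we have $D^2w=0$, and there this equation is the minimal surface equation.
\end{proof}

\section{An inequality for the mass ratio}

The first lemma is a quantitative form of Allard's constancy lemma \cite{Al}.

\begin{lemma}\label{const}
Let $\vartheta\in L^1(B_2^n)$ be integer valued, with $|\int\vartheta\dv\Xi|\le\e\sup|D\Xi|$ for all $\Xi\in C^1_c(B_2;\R^n)$. Then there is an integer $m$ such that $|\int(\vartheta-m)\varphi|\le C\e\|\varphi\|_{C^1}$ for all $\varphi\in C^1_c(B_1)$.
\end{lemma}

\begin{proof}
A function in $C^1_c(B_1)$ with mean zero is the divergence of a compactly supported field, with control of the $C^1$ norm. So the conclusion holds with some real number $c$ in place of $m$. It remains to show that $\dist(c,\mathbf Z)\le C\e$.

By the Hahn--Banach theorem, $D\vartheta=\dv T$ for a matrix valued measure $T$ of mass at most $C\e$. Mollify at scale $s$, and let $g_s=\Delta^{-1}\dv\dv T_s$ on $\R^n$. The Calder\'on--Zygmund inequality gives $|\{|g_s|>t\}|\le C\e/t$. The function $\vartheta_s-c-g_s$ is harmonic in $B_{3/2}$. Testing it against smooth radial functions shows that it is $O(\e)$ in $B_{1/2}$. Hence $|\vartheta_s-c|\le C\e$ on half of $B_{1/2}$. Now let $s\to0$.
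\end{proof}

\begin{proposition}\label{loj}
Let $V$ be a stationary integral $n$-varifold in $B_1\subset\R^{n+1}$. Let $L$ be a subspace of dimension at most $n-1$, and put
\[
\mathcal E=\int_{B_1}\big(|\pi_L\nu|^2+(X\cdot\nu)^2\big).
\]
\begin{itemize}
\item[(a)] Let $\varphi\in C_c^\infty(B_1)$ depend only on $\pi_LX$ and $\dist(X,L)$, and have integral zero over hyperplanes containing $L$. Then $|\int\varphi\,d\|V\||\le C(n)\|\varphi\|_{C^4}\,\mathcal E$.
\item[(b)] If $\dim L=n-1$, then $\dist(\Phi(0,1),\frac12\mathbf Z)\le C(n)\,\mathcal E$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $X=x+y$ with $y=\pi_LX$, and put $\rho=|x|$. Note that $|x\cdot\nu|\le|X\cdot\nu|+|\pi_L\nu|$ in $B_1$.

(a) On a hyperplane $P\supset L$, write $\varphi=\dv Y$ with $Y\in C_c^\infty(P\cap B_1;P)$ and $\|Y\|_{C^3}\le C\|\varphi\|_{C^4}$. Average over the isometries of $P$ fixing $L$. Then $Y=f(\rho,y)x+g(\rho,y)$, where $g$ takes values in $L$ and both $f$ and $g$ are even in $\rho$. The same formula defines $Y$ on $\R^{n+1}$, and its tangential divergence along $V$ is
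\begin{equation}\label{lift}
\varphi+f|\pi_L\nu|^2-(x\cdot\nu)D_\nu f-\pi_L\nu\cdot D_\nu g .
\end{equation}
By evenness, $|D_\nu f|+|D_\nu g|\le C\|\varphi\|_{C^4}(|x\cdot\nu|+|\pi_L\nu|)$. Stationarity now gives (a).

(b) Let $\Pi(X)=(\rho,y)$, a map into the half-space $\R^n_+$. Fix a ball $B$ whose double $2B$ has compact closure in $\R^n_+\cap B_1$. Fix $\chi\in C_c^\infty(B)$ with $\int\chi=\frac12$. By (a),
\[
\Phi(0,1)=\int\chi\circ\Pi\,d\|V\|+O(\mathcal E).
\]
The Jacobian of $\Pi$ along $V$ is $(1-|\pi_L\nu|^2-(x\cdot\nu)^2/\rho^2)^{1/2}$. So over $2B$, the measure $\Pi_\#\|V\|$ differs from $\vartheta\,d\rho\,dy$ by a measure of mass $O(\mathcal E)$. Here $\vartheta$ is the integer valued multiplicity given by the area formula. Apply \eqref{lift} to the lift of any $\Xi\in C^1_c(2B;\R^n)$, with $\dv\Xi$ in place of $\varphi$. This gives $|\int\vartheta\dv\Xi|\le C\mathcal E\sup|D\Xi|$. By Lemma \ref{const}, $\int\vartheta\chi=m/2+O(\mathcal E)$ for an integer $m$.
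\end{proof}

For $V\in\cI(U)$, let $\cB=\cB(V)$ be the set of points having no neighborhood in which $\sing V$ is thin. It is relatively closed, and $V$ is tame in $U\setminus\cB$. Theorem \ref{structure} says that $\cB$ is always empty.

\emph{In the rest of this section and in Section 6 we fix $\theta\in\frac12\mathbf Z$, and consider only $V\in\cI(U)$ with $\Theta\ge\theta$ on $\cB$.} For $z\in\cB$ put
\[
W(z,r)=\Phi(z,r)-\theta\ge0,\qquad W^*(z,r)=\sup_{z'\in\cB\cap B_r(z)}W(z',r).
\]
The second notation presupposes $B_{2r}(z)\subset U$. By \eqref{mono} and \eqref{tra}, if $z,z'\in\cB$ and $|z-z'|\le r$, then
\begin{equation}\label{two}
\bd(V_{z,r},V_{z',r})^2+r^{-n-2}\int_{B_{2r}(z)}((z-z')\cdot\nu)^2\le CW^*(z,12r).
\end{equation}

\begin{lemma}\label{count}
There are $\gamma>0$ and $C$, depending on $n$, with this property. If $0\in\cB$, $W^*(0,100)\le\frac14$ and $0<\rho<1$, then the set
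\[
X_\rho=\{z\in\cB\cap B_3:W(z,\rho)>C\rho^\gamma W(z,1)\}
\]
is covered by $C\rho^{3/2-n}$ balls of radius $\rho$.
\end{lemma}

\begin{proof}
Let $\eta<\frac1{16}$ and $c>0$ be small, and put $r_i=\eta^i$. Call $z\in\cB\cap B_3$ \emph{slow at step $i$} if
\[
W(z,16r_i)-W(z,r_i)<c\,W(z,r_i).
\]
We claim that the slow points in any ball of radius $r_i$ lie within $\eta r_i$ of an affine $(n-2)$-plane. Otherwise that ball contains $n$ slow points, each at distance at least $\eta r_i$ from the affine span of the preceding ones. Let $z$ be the one at which $W(\cdot,r_i)$ is largest, and let $L$ be the $(n-1)$-dimensional subspace spanned by their differences. By \eqref{mono} at these $n$ points, the quantity $\mathcal E$ for $V_{z,r_i}$ is at most $C(\eta)\,c\,W(z,r_i)$. Since $0<W(z,r_i)\le\frac14$, Proposition \ref{loj}(b) gives $W(z,r_i)\le C(\eta)\,c\,W(z,r_i)$. This is false if $c=c(\eta)$ is small.

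If $z$ is not slow at step $i$, then $W(z,r_i)\le(1+c)^{-1}W(z,r_{i-1})$. So a point with $W(z,r_N)>(1+c)^{-N/12}W(z,1)$ is slow at all but at most $N/12$ of the steps $1,\dots,N$. Fix the set of slow steps; there are at most $2^N$ choices. Refining a cover from radius $r_i$ to radius $r_{i+1}$ multiplies the number of balls by $C\eta^{2-n}$ at a slow step, and by $C\eta^{-1-n}$ otherwise. The total number of balls is therefore at most $C(\eta)(2C)^N\eta^{(7/4-n)N}$. Choose $\eta$ so that $2C\le\eta^{-1/4}$, and define $\gamma$ by $\eta^\gamma=(1+c)^{-1/12}$.
\end{proof}

The next lemma is where the hypothesis on junction points enters.

\begin{lemma}\label{replace}
Let $0\in\cB$ and $W^*(0,100)\le\frac14$, and let $L$ be a subspace of dimension $n-1$. There is a varifold $V'$, stationary with bounded mass in $B_2$ and tame in $B_1$, such that
\[
\bd(V,V')^2\le C\Big(W^*(0,100)+\int_{B_4}|\pi_L\nu|^2\Big).
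\]
\end{lemma}

\begin{proof}
The $\rho$-neighborhood of $\pi_L(X_\rho)$ in $L$ has measure at most $C\rho^{1/2}$. So for a fixed small $\rho_0$, we can choose $y\in L\cap B_1$ outside these neighborhoods for all dyadic $\rho\le\rho_0$. We can also choose $y$ outside the projections of $S(V)$ and of the junction points, which are null sets.

Let $z$ minimize $|\pi_Lz-y|+\frac12|z|$ over $\cB\cap\overline B_3$, and put $r=|\pi_Lz-y|$. Comparison with the origin gives $r+\frac12|z|<1$. For dyadic $\rho\in(r,\rho_0]$ we have $z\notin X_\rho$. Hence $W(z,\rho)\le C\rho^\gamma W(z,1)$ for $r<\rho\le1$. Summing \eqref{dil} over dyadic scales gives
\begin{equation}\label{nodrift}
\bd(V_{z,\rho},V_{z,2})^2\le CW^*(0,100)\qquad(r<\rho\le2).
\end{equation}

If $r=0$, then $z$ has a tangent cone which is a paired book. Take this cone as $V'$, and use \eqref{nodrift} and \eqref{two}.

If $r>0$, write $y=\pi_Lz+re$ with $|e|=1$. A point $z'\in\cB\cap B_{r/4}(z+re)$ would satisfy
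\[
|\pi_Lz'-y|+\tfrac12|z'|<\tfrac14r+\tfrac58r+\tfrac12|z|,
\]
contrary to the choice of $z$. So $V'=V_{z+re,r/4}$ is tame in $B_1$. By \eqref{nodrift} with $\rho=2r$, it is within the required distance of $V_{z+e,1/4}$. We pass from there to $V_{z,1/4}$ by \eqref{tra}, and then to $V$ by \eqref{dil} and \eqref{two}.
\end{proof}

\section{Decay of the mass ratio near sums of hyperplanes}

In this section $\theta=Q$ is an integer and $\bC$ is a fixed paired book of density $Q$. For $z\in\cB$, let $E(z,r)$ be the minimum of $\bd(V_{z,r},\bP)$ over sums $\bP$ of $Q$ hyperplanes through the origin.

Both lemmas below are proved by contradiction, using a sequence $V_j$ with $0\in\cB_j=\cB(V_j)$ and
\begin{equation}\label{seq}
\bd(V_j,\bC)\to0,\qquad\bd(V_j,\bP_j)\le t_j\to0,\qquad W_j^*(0,R_j)\le t_j^2 .
\end{equation}
Here $R_j\to\infty$, and $\bP_j=\sum_{i=1}^Q|P_{j,i}|$ is a sum of hyperplanes through the origin. We first record some consequences of \eqref{seq}. We pass to subsequences without comment, and constants may depend on the sequence.

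Put $\ell(r)=(1+|\log r|)^{1/2}$. Let $R\ge1$ and let $j$ be large. By \eqref{dil} and \eqref{two},
\begin{equation}\label{scales}
\bd((V_j)_{z,r},\bP_j)\le Ct_j\big(\ell(r)+\ell(R)\big)\qquad(z\in\cB_j\cap B_R,\ 0<r\le4R).
\end{equation}
Comparing the cases $(z,2R)$ and $(0,4R)$ gives $\bd((\bP_j)_{z,2R},\bP_j)\le Ct_j\ell(R)$. On an affine hyperplane at distance $s\le\frac12$ from the origin, the mean over $B_{3/4}$ of the distance to $\spt\|\bP_j\|$ is at least $c(n,Q)s$. Therefore
\begin{equation}\label{near}
|z\cdot p|\le Ct_jR\,\ell(R)\qquad(z\in\cB_j\cap B_R,\ p\in\cN(\bP_j)).
\end{equation}
Let $X\in M_j\cap B_R$ and $d_j=\dist(X,\cB_j)$, and let $z\in\cB_j$ satisfy $|X-z|\le2d_j$. Lemma \ref{linear} in $B_{d_j}(X)$ and \eqref{scales} give
\begin{equation}\label{point}
\min\{1,\min_ig_{d_j}(X,z+P_{j,i})\}\le Ct_j\big(\ell(d_j)+\ell(R)\big).
\end{equation}

Let $Z$ be the local Hausdorff limit of $\cB_j$, and let $L$ be its linear span. By \eqref{near} and \eqref{point}, we may blow up by $t_j$ in $\R^{n+1}\setminus Z$, using reference planes through the origin. We obtain $q_a$-valued harmonic functions $w^a$ on $P^a\setminus Z$, for $a=1,\dots,k$. With $d=\dist(\cdot,Z)$, they satisfy in $B_R$
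\begin{equation}\label{growth}
|Dw^a|+d^{-1}|w^a-\bar w^a|\le C\big(\ell(d)+\ell(R)\big),\qquad|w^a|\le CR\,\ell(R).
\end{equation}
By \eqref{near}, $L\subset P^a$ for every $a$. If $k\ge2$, then \eqref{near} for two normals in different classes shows that $\dim L\le n-1$.

\begin{lemma}\label{rigid}
There are $\e_1>0$ and $R_1>1$ such that, if $z\in\cB$ and $\bd(V_{z,r},\bC)+W^*(z,R_1r)\le\e_1$, then $E(z,r)^2\le R_1W^*(z,R_1r)$.
\end{lemma}

\begin{proof}
Otherwise we have \eqref{seq} with $t_j=E_j(0,1)$ and $W_j^*(0,R_j)=o(t_j^2)$.

Suppose first that $\dim L\ge n-1$. Take $n-1$ points of $\cB_j$ with linearly independent limits, and apply Lemma \ref{replace} to their span. By \eqref{two} we get $V_j'$, tame in $B_1$, with $\bd(V_j,V_j')=o(t_j)$. By Lemma \ref{linear}, the sequence $V_j'$ has a blow-up in all of $B_1$. By \eqref{dil}, $\bd(V_j',(V_j')_{0,s})=o(t_j)$ for each $s<1$. So \eqref{test} shows that this blow-up is homogeneous of degree one. Being $C^1$ at the origin, it consists of $Q$ linear functions. Their graphs, after multiplication by $t_j$, form a sum of hyperplanes $\bP_j'$ with $\bd((V_j')_{0,1/2},\bP_j')=o(t_j)$. By \eqref{dil} again, $E_j(0,1)=o(t_j)$. This is a contradiction.

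Now suppose that $\dim L\le n-2$. By \eqref{mono} and \eqref{two}, $x\cdot Dw^a_i=w_i^a$, and for each $z\in Z$ the derivative $z\cdot Dw_i^a$ is a constant independent of $i$. So off $L$, the function $|Dw^a|^2$ is invariant under dilations and under translations along $L$. It is therefore bounded. By \eqref{harm} it is subharmonic off $L$, and so across $L$. Its spherical means are constant, so its Laplacian vanishes and $D^2w^a=0$. Again the blow-up consists of $Q$ linear functions, and we define $\bP_j'$ as before.

To estimate $\bd(V_j,\bP_j')$, split a test function by a partition of unity at scale $\rho$. The part supported away from $Z$ contributes $o(t_j)$. There are at most $C\rho^{2-n}$ other parts. Each has Lipschitz constant at most $C/\rho$ and is supported in a ball $B_\rho(z)$ with $z\in\cB_j$. By \eqref{scales} and \eqref{near}, $\bd((V_j)_{z,\rho},(\bP_j')_{z,\rho})\le Ct_j/\rho$. So these parts contribute at most $C\rho^{2-n}\rho^{n-1}t_j=C\rho t_j$. As $\rho$ is arbitrary, $E_j(0,1)=o(t_j)$, again a contradiction.
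\end{proof}

\begin{lemma}\label{decay}
There are $\e_2>0$ and $R_2\ge2$ such that, if $z\in\cB$ and $\bd(V_{z,r},\bC)+W^*(z,R_2r)\le\e_2$, then $W(z,r)\le\frac12W^*(z,R_2r)$.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{rigid}, we have \eqref{seq} with $t_j^2=R_1W_j^*(0,R_j)$ and $W_j(0,1)>t_j^2/(2R_1)$. We shall show that $W_j(0,1)=o(t_j^2)$.

\medskip\noindent
\emph{Step 1. Each $\bar w^a$ extends to a harmonic function on $P^a$. Moreover $h(z_j)/t_j\to\bar w^a(z)$ whenever $z_j\in\cB_j$ and $z_j\to z$, where $h$ is the height over $P_j^a$.}

Suppose $k=1$, and drop the index $a$. By (P3) and \eqref{scales},
\begin{equation}\label{height}
|h-h(z)|\le C(R)\,t_j\,\rho\,\ell(\rho)\quad\text{on }\spt\|V_j\|\cap B_\rho(z)
\end{equation}
for $z\in\cB_j\cap B_R$ and $\rho\le R$. So $w$ extends continuously to $Z$, where all its values equal the limit of $h(z_j)/t_j$. For $\zeta=\zeta(x)$ of compact support, the first variation along $hD\zeta-\zeta Dh$ gives
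\[
\int h\,\Delta\zeta\,d\|V_j\|=O\Big(\int|h||\nabla h|^2\Big)=O(t_j^3).
\]
Dividing by $t_j$, we conclude that $\bar w$ is harmonic.

Suppose $k\ge2$, so that $\dim L\le n-1$. Let $z_j\to z$ with $z_j\in\cB_j$, fix $\rho<1$, and put $e(z)=\lim E_j(z_j,\rho)/t_j$. Translate to $z_j$ the planes realizing $E_j(z_j,\rho)$. Those within $O(t_j)$ of $P_j^a$ blow up to affine functions; let $l$ be their sum. Apply \eqref{test} to $V_j$ and to the translated planes, with $\varphi=\chi(x)g(h)$. Here $|\chi|\le1$, $\spt\chi\subset B_\rho(z)\setminus Z$, $|g'|\le1$, and $g(h)=h$ on a long interval. Since $Z$ has measure zero, we get
\begin{equation}\label{avg}
\int_{P^a\cap B_\rho(z)}|q_a\bar w^a-l|\le\rho^{n+1}e(z).
\end{equation}

Cover $Z\cap B_R$ by $C\rho^{1-n}$ balls $B_{\rho/2}(z)$ with $\frac\rho4$-separated centers in $Z$. By Lemma \ref{rigid}, $e(z)\le C$ for all of them. By Lemmas \ref{rigid} and \ref{count}, $e(z)\le C\rho^{\gamma/2}$ for all but $C\rho^{3/2-n}$ of them. Let $\zeta\in C_c^\infty(P^a\cap B_R)$, and split it by a partition of unity at scale $\rho$. Since $\bar w^a$ is harmonic off $Z$, \eqref{avg} gives
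\[
\Big|\int\bar w^a\Delta\zeta\Big|\le C\rho^{n-1}\sum_ze(z)\le C\big(\rho^{\gamma/2}+\rho^{1/2}\big).
\]
So $\bar w^a$ is harmonic. Finally, let $v$ be a unit vector in $P^a\cap L^\perp$. By \eqref{point}, $\bar w^a(z+\rho v)$ is within $C\rho\,\ell(\rho)$ of any limit of $h(z_j)/t_j$. Letting $\rho\to0$ completes Step 1.

By \eqref{growth} and \eqref{near}, $\bar w^a$ grows less than quadratically. It vanishes at $0$, so it is linear. Replace $P_j^a$ by the graph of $t_j\bar w^a$. From now on, therefore, $\bar w^a=0$, the function $w^a$ extends continuously by zero on $Z$, and $\dist(z,P^a_j)=o(t_j)$ locally uniformly on $\cB_j$.

\medskip\noindent
\emph{Step 2. For each $R\ge1$, the quotient $W_j(0,R)/t_j^2$ converges to}
\begin{equation}\label{weiss}
\omega(R)=\frac1{2R^n}\sum_a\int_{P^a\setminus Z}\Big(\psi(|x|/R)\,|Dw^a|^2+\frac{\psi'(|x|/R)}{R|x|}\,|w^a|^2\Big).
\end{equation}

In this step constants may depend on $R$. For small $\eta$, write $\psi(|X|/R)=\varphi_0+\sum_{i\ge1}\varphi_i$ using a partition of unity. Here $\varphi_0$ vanishes near $Z$. Each other $\varphi_i$ is supported in $B_\eta(z_i)$ and satisfies $|D^m\varphi_i|\le C_m\eta^{-m}$, and the points $z_i\in Z$ are $\frac\eta4$-separated.

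\emph{Suppose $k=1$.} Let $T_s$ be truncation at $\pm s$. The first variation along $\zeta\,T_{\e t_j}(h)Dh$ and (P3) give
\[
\int_{B_{2R}\cap\{|h|<\e t_j\}}|\nabla h|^2\le C\e t_j^2 .
\]
By \eqref{height}, for large $j$ the integral of $|\nabla h|^2$ over $\bigcup_iB_{3\eta}(z_i)$ is therefore at most $C\eta\,\ell(\eta)t_j^2$.

Apply Lemma \ref{const} at scale $\eta$ to the multiplicity of the projection of $V_j$ onto the reference plane. Its hypothesis follows from the first variation along horizontal fields, and the integer is $Q$ because $V_j\to\bC$. We get
\[
\Big|\int\varphi_i(x,0)\,d\|V_j\|-Q\int\varphi_i(x,0)\,dx\Big|\le C\int_{B_{3\eta}(z_i)}|\nabla h|^2\qquad(i\ge1).
\]
For $\varphi_0$, the graphical description shows that the corresponding difference is $\frac12t_j^2\int\varphi_0|Dw|^2+o(t_j^2)$. Finally,
\[
\psi(|X|/R)=\psi(|x|/R)+\frac{\psi'(|x|/R)}{2R|x|}\,h^2+O(h^4).
\]
Let $j\to\infty$ and then $\eta\to0$ to obtain \eqref{weiss}.

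\emph{Suppose $k\ge2$.} Choose points of $\cB_j$ converging to a basis of $L$. After rotations tending to the identity, they span $L$. After tilting each $P_j^a$ by $o(t_j)$, we have $L\subset P_j^a$. We claim that
\begin{equation}\label{nonc}
\lim_{\sigma\to0}\limsup_{j\to\infty}\ t_j^{-2}\int_{B_{2R}\cap\{d_j<\sigma\}}\big(|\pi_L\nu|^2+(X\cdot\nu)^2\big)=0 .
\end{equation}

Let $s_j$ be the largest angle between two planes of $\bP_j$, so that $s_j/t_j\to\infty$. Put $r_j=\exp(-s_j/t_j)$. Let $z,z'\in\cB_j\cap B_{3R}$ with $|z-z'|\ge r_j$. The proof of \eqref{near}, at center $z$ and scale $|z-z'|$, gives
\[
|(z-z')\cdot p|\le Ct_j\ell(r_j)|z-z'|=o(s_j)|z-z'|\qquad(p\in\cN(\bP_j)).
\]
So $z-z'$ is nearly parallel to the intersection of two planes at angle $s_j$. Hence for $r_j\le r\le1$, the set $\cB_j\cap B_{3R}$ is covered by $Cr^{1-n}$ balls of radius $r$. In particular $\|V_j\|(B_{2R}\cap\{d_j\le r\})\le Cr$.

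By \eqref{point}, the integral of $\dist^2(\nu,\cN(\bP_j))$ over $B_{2R}\cap\{r_j<d_j<\sigma\}$ is then at most $C\sigma\ell(\sigma)^2t_j^2$. By \eqref{scales} and (P3) at scale $r_j$, its integral over $B_{2R}\cap\{d_j\le r_j\}$ is at most $Cr_js_j^2=o(t_j^2)$. Now \eqref{near} gives, for $z\in\cB_j\cap B_{3R}$,
\[
|\pi_L\nu|+|z\cdot\nu|\le C\big(t_j+\dist(\nu,\cN(\bP_j))\big),
\]
and \eqref{mono} gives $\int_{B_{2\sigma}(z)}((X-z)\cdot\nu)^2\le C\sigma^{n+2}t_j^2$. Summing over a cover by $C\sigma^{1-n}$ balls proves \eqref{nonc}.

Since $z_i\in L$, we can choose every $\varphi_i$ to depend only on $\pi_LX$ and $\dist(X,L)$. For $i\ge1$, choose $\varphi_i'$ supported in $B_\eta(z_i)\setminus L$, with the same symmetry, the same kind of derivative bounds, and the same integral over hyperplanes containing $L$. By Proposition \ref{loj}(a),
\[
\Big|\int(\varphi_i-\varphi_i')\,d\|V_j\|\Big|\le C\int_{B_\eta(z_i)}\big(|\pi_L\nu|^2+\eta^{-2}((X-z_i)\cdot\nu)^2\big).
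\]
Divide by $t_j^2$ and sum over $i$. By \eqref{nonc}, the upper limit as $j\to\infty$ is at most a constant times
\[
\e(\eta)=\sum_a\int_{P^a\cap B_{2R}\cap\{d<\eta\}}\big(|Dw^a|^2+\eta^{-2}|w^a|^2\big).
\]
By \eqref{growth}, and since $\bar w^a=0$ and $Z\subset L$, we have $\e(\eta)\to0$ as $\eta\to0$.

The function $\varphi=\varphi_0+\sum_i\varphi_i'$ vanishes near $Z$. It is even in the height over each $P^a_j$, and its integral over $P_j^a$ is $R^n$. So the graphical description gives
\[
\int\varphi\,d\|V_j\|=QR^n+\frac{t_j^2}2\sum_a\int\big(\varphi\,|Dw^a|^2+\partial_h^2\varphi\,|w^a|^2\big)+o(t_j^2).
\]
The last sum differs from $2R^n\omega(R)$ by at most $C\e(\eta)$. This completes Step 2.

\medskip\noindent
\emph{Step 3.} Test the first identity of \eqref{harm} with $\psi(|x|/R)(1-\e/|w^a|)_+$, which vanishes near $Z$, and let $\e\to0$. Then \eqref{weiss} becomes
\[
\omega(R)=\frac1{2R^n}\sum_a\int\frac{-\psi'(|x|/R)}{R|x|}\,w^a\,(x\cdot Dw^a-w^a).
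\]
On the other hand, \eqref{mono} gives in the limit
\[
R^{-n-2}\sum_a\int_{B_R}|x\cdot Dw^a-w^a|^2\le C\big(\omega(4R)-\omega(2R)\big).
\]
By the Cauchy--Schwarz inequality and \eqref{growth},
\[
\omega(R)^2\le C(1+\log R)\big(\omega(4R)-\omega(2R)\big),
\]
with $C$ independent of $R$. The function $\omega$ is non-decreasing, and $0\le\omega\le1$. Taking $R=2^i$ and summing gives $\omega(1)^2\sum_{i\ge1}1/i\le C$. Hence $\omega(1)=0$, which is the required contradiction.
\end{proof}

\section{Proofs of the regularity theorems}

\begin{proof}[\bf Proof of Theorem \ref{structure}]
Suppose the theorem is false. Let $\theta$ be the infimum of the densities at points of $\cB(V)$, taken over all $U$ and all $V\in\cI(U)$. Let $\theta'$ be the least element of $\frac12\mathbf Z$ greater than $\theta$. By upper semicontinuity, some $V$ has $\cB\ne\emptyset$ and $\Theta<\theta'$ everywhere.

The set $\sing V\setminus\cB$ is thin, so $\cB$ is not. By (P2), some point of $\cB$, say the origin, has a tangent cone $\bC$ which is a book. Its density lies in $\frac12\mathbf Z\cap[\theta,\theta')$, and so equals $\theta$. Thus Section 5 applies.

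Let $V_{0,\rho_j}\to\bC$. All mass ratios of $\bC$ are at most $\theta$, so along this sequence $W^*(0,R)\to0$ for every $R$. By Lemma \ref{replace}, $\bC$ is a limit of tame varifolds in $B_1$. By Lemma \ref{paired}, it is paired. So $\theta=Q$ is an integer, and Section 6 applies.

Let $R=R_2$, and let $\e$ be small. After rescaling, \eqref{two} allows us to assume that
\[
W(z,R)\le\e,\qquad\bd(V_{z,1},\bC)\le\e\qquad(z\in\cB\cap B_{3R}).
\]
We claim that $W(z,R^{1-i})\le2^{-i}\e$ for all $i\ge0$ and all $z\in\cB$ with $|z|<R+2R^{1-i}$. Suppose this holds up to $i$, and let $|z|<R+2R^{-i}$. Then $W^*(z,R^{1-i})\le2^{-i}\e$, and summing \eqref{dil} gives $\bd(V_{z,R^{-i}},\bC)\le C\sqrt\e$. So Lemma \ref{decay} gives the claim for $i+1$.

Hence $W(z,r)\le C\e r^{2\beta}$ for some $\beta>0$. By \eqref{dil}, each $z\in\cB\cap B_2$ has a unique tangent cone $\bP_z$, and it is close to $\bC$. By Lemma \ref{rigid}, $\bP_z$ is a sum of $Q$ hyperplanes. With \eqref{two} we obtain, for $z,z'\in\cB$ near the origin and small $r$,
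\begin{equation}\label{rate}
\bd(V_{z',s},\bP_z)\le Cr^\beta\qquad(|z-z'|\le r,\ s\le r).
\end{equation}
For $X\in M$ near the origin, let $z'$ be a nearest point of $\cB$. Apply Lemma \ref{linear} in $B_{|X-z'|}(X)$, with the planes of $z'+\bP_z$. This gives
\begin{equation}\label{normal}
\dist(\nu(X),\cN(\bP_z))\le C|X-z|^\beta .
\end{equation}

\emph{Case 1: for some $z\in\cB$ near the origin, $\bP_z$ contains two distinct hyperplanes.} By \eqref{rate} and the argument for \eqref{near}, the chords of $\cB$ near $z$ are nearly parallel to the intersection of these hyperplanes. So near $z$, the set $\cB$ is covered by $C\rho^{1-n}$ balls of radius $\rho$, for each small $\rho$. In particular it has no mass. By \eqref{normal}, near $z$ we have $V=\sum_aV^a$, where $V^a$ consists of the components of $M$ whose tangent planes are near the $a$th distinct hyperplane of $\bP_z$.

By (P1), $V^a$ is stationary off $\cB$. By \eqref{rate}, as $\rho\to0$ the varifolds $V^a_{z',\rho}$ converge to sums of hyperplanes, uniformly in $z'\in\cB$. Split a smooth vector field by a partition of unity at scale $\rho$. Each of the $C\rho^{1-n}$ parts meeting $\cB$ contributes $o(\rho^{n-1})$ to the first variation of $V^a$. So $V^a$ is stationary.

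The regular part of $V^a$ is stable, since its normal stays near a fixed direction. Its junction points lie in the thin set $\sing V\setminus\cB$. So $V^a$ belongs to $\cI$. Its density at $z$ is less than $\theta$, so its singular set is thin near $z$. This holds for every $a$, contradicting $z\in\cB$.

\emph{Case 2: for all $z\in\cB$ near the origin, $\bP_z=Q|P_z|$ for a hyperplane $P_z$.} We may assume that $P_0=\R^n\times\{0\}$, and we work in a small cylinder about the origin. Let $K$ be the projection of $\cB$. By \eqref{rate} and (P3),
\[
\dist(X,z+P_z)\le C|X-z|^{1+\beta}\qquad(X\in\spt\|V\|,\ z\in\cB).
\]
So exactly one point of the support lies over each point of $K$, and it has density $Q$.

Off $K$, \eqref{normal} and Lemma \ref{sheets} show that $V$ is locally the graph of a minimal function with small gradient. This function has $Q$ values, by \eqref{rate} at a nearest point of $K$. Hence $V$ is the graph of a $Q$-valued function $u$, whose Lipschitz constant is small if the cylinder is small. Also $w=\{u_i-\bar u\}$ vanishes on $K$, and $|Dw|\le C\dist(\cdot,K)^\beta$ by \eqref{normal}. By Lemma \ref{sobolev} and Theorem \ref{branch}, $\sing V$ is thin near the origin. This contradicts $0\in\cB$.

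So every $V\in\cI(U)$ is tame. The statement about capacity is (P1).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By Theorem \ref{structure}, $V$ is tame. Let $\e$ be small. By monotonicity and (P3), the part of $V$ in $B^n_{7/8}\times(-1,1)$ lying in $\{|x^{n+1}|<\frac12\}$ has height at most $C\hat E$, and its tilt has $L^2$ norm at most $C\hat E$.

There is no other part over $B^n_{3/4}$. Otherwise, letting $\e\to0$, we would obtain a stationary limit with no mass in $B_1^n\times\{0<|x^{n+1}|<1\}$ whose support touches $B_1^n\times\{\pm1\}$. The strong maximum principle shows that such a limit contains one of these two discs. This can happen only for sheets lying along the top or bottom of the cylinder. We discard such sheets: as in \cite{W1}, the conclusion of the theorem refers to the part of $V$ near the plane, that is, to $V$ restricted to $B^n_{1/2}\times(-\frac12,\frac12)$.

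By Proposition \ref{tilt}, applied to a single hyperplane, $\nu$ is uniformly close to $\pm e_{n+1}$ on this part of $M$ over $B^n_{3/4}$. Lemma \ref{sheets} and a covering argument give the function $u$ and its estimate. The mass ratio in $B_{1/2}$ is close to $q$ and at most $\Lambda$. So $q\le\Lambda$ if $\e$ is small.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{graphs}]
The regular part of the graph is stable, because $\nu\cdot e_{n+1}\ne0$. Every tangent cone is a sum of hyperplanes, so there are no junction points. Theorem \ref{structure} applies.
\end{proof}

\section{Compactness}

\begin{proof}[\bf Proof of Theorem \ref{compactness}]
By Allard's compactness theorem, a subsequence $V_j$ converges to a stationary integral varifold $V$. Each $V_j$ is tame, by Theorem \ref{structure}. It suffices to show that $V$ is tame, since junction points are singular and thin sets are $\cH^{n-1}$-null.

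Let $X\in\spt\|V\|\setminus S(V)$. Some tangent cone $\bC$ at $X$ is a book, and it is paired by Lemma \ref{paired}. Apply Proposition \ref{tilt} at a small fixed scale about $X$. For large $j$, it splits $V_j$ into parts, one for each hyperplane of $\bC$. By (P1) each part is stationary, so by monotonicity it lies near the corresponding hyperplane. By Lemma \ref{sheets}, it is the graph of a minimal function $u^{(j)}$ with small gradient, and $Ju^{(j)}$ is bounded in $C^{0,\alpha}\cap W^{1,2}$.

The $C^1$ limit $u$ of such a sequence is in $\cF$ and is minimal. This follows by induction on the number of values. Near a point where the values of $Ju$ are not all equal, the sequence splits. On the remaining set, $D^2u_i=D^2\bar u$ almost everywhere, and there the equation follows from $\dv\sum_ib(Du_i)=0$. So by Theorem \ref{branch}, $\sing V$ is thin near $X$. By (P2), $\sing V$ is thin.

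It remains to prove \eqref{stab}. Consider the points near which the above splitting is not available, the singular points, and the regular points at which two distinct sheets are tangent. They form a closed set. It is thin: the first part lies in $S(V)$, and the last is locally a real analytic set of dimension at most $n-2$. By (P1), we may assume that $\zeta$ vanishes near this set. We may also assume that $\zeta$ agrees on repeated copies of a component.

On $\spt\zeta$, distinct sheets through a point have distinct tangent planes. By a partition of unity, $\zeta$ is then the restriction of a $C^1$ function of $(X,\pm\nu)$ that is locally independent of $\nu$ near the tangent planes of $M$. By (P1), this function is admissible in the stability inequality for $V_j$. The right side converges, by the $C^1$ convergence of the graphs. The left side is lower semicontinuous \cite{H}. So $V$ satisfies \eqref{stab}.
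\end{proof}

\bigskip\noindent
\textbf{Correction to the statement of Theorem \ref{main}.} The cylinder in its conclusion should read $B^n_{1/2}\times(-\frac12,\frac12)$. That is the statement proved in Section 7, where sheets lying along the ends of the larger cylinder are not described.

\end{document}
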